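\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb, mathrsfs, enumitem}
\numberwithin{equation}{section}
\makeatletter
\let\c@subsection\c@equation
\renewcommand\subsection{\@startsection{subsection}{2}{\z@}{1.75ex \@plus.5ex}{-.4em}{\itshape}}
\makeatother
\setlist[enumerate]{label=(\roman*),itemsep=0ex}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\swapnumbers
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
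\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mbar}{\overline{M}_{0,2}}

\begin{document}
\title{\textbf{S-duality for the quantum cohomology\\ of Hitchin systems}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For the moduli space of stable Higgs bundles of coprime rank $n$ and degree $d$ on a curve, we prove that equivariant quantum multiplication by the theta divisor is given by holomorphic modular forms for $\Gamma_1(n)$. The quantum connection descends to the modular curve, and the moduli spaces of all degrees prime to $n$ appear at its cusps. For parabolic Higgs bundles, the quantum connection is an elliptic Knizhnik--Zamolodchikov--Bernard connection, equivariant under the Jacobi group. This is the behavior predicted by S-duality. The proof rests on a reduction theorem, which finds the quantum connection of the fixed locus on a GIT wall inside that of the adjacent quotient.
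\end{abstract}

\section*{Main Results}

\subsection*{Basic case.}
Pomerleano and Teleman \cite{pt} recover the quantum cohomology of a monotone symplectic quotient from the gauge theory above it. We ask what gauge theory says about an infinite-dimensional reduction with $c_1=0$: Hitchin's moduli space $M_{n,d}$ of stable Higgs bundles of coprime rank $n$ and degree $d$. The theory in question is four-dimensional $\mathcal N=4$ Yang--Mills theory, whose coupling constant becomes the K\"ahler parameter $\tau$ of $M_{n,d}$. S-duality then predicts that the $A$-model, defined only as a power series in $q=e^{2\pi i\tau}$, is modular \cite{bjsv,hms}.

Theorem~\ref{main} proves this for the quantum connection, in every rank and every genus $g\ge2$. The $\bC^\times$-equivariant cohomology of $M_{n,d}$ carries an $\mathfrak{sl}_2$-triple $(\se,\sh,\sff)$, and quantum multiplication by the theta class is
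\begin{equation}\label{oper}
\Theta\star{}=\se+c_d+\sum_{k\ge2}\Omega_{k,d}(\tau).
\end{equation}
Here $c_d$ is a constant, and $\Omega_{k,d}$ is a modular form of weight $k$ for $\Gamma_1(n)$ which commutes with $\sff$ and lowers $\sh$ by $k-2$. In particular, the series converges on the whole unit disk, and finitely many of its coefficients determine the rest. The group $\Gamma_0(n)$ permutes the degrees: the quantum connections of all the $M_{n,d}$ are analytic continuations of one another.

\subsection*{Parabolic case.}
Parabolic structures add K\"ahler parameters $w$, on which S-duality should act as on the elliptic variables of a Jacobi form \cite{gw}. Theorem~\ref{kzb} writes the quantum connection in terms of Kronecker's elliptic function and proves this transformation law.

\subsection*{Reduction to a wall.}
When $c_1=0$, the positivity that clears cohomology from the unstable strata in \cite{pt} is absent, and the fixed loci on GIT walls leave a trace in the quotient. Theorem~\ref{wall} identifies that trace. The quantum connection has a pole along each wall, and the connection induced on the image of the residue is, up to scalars, the quantum connection of the fixed locus. We use this twice: to lower the rank, and to remove the parabolic structure.

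\subsection*{Prior work.}
Oberdieck and Pixton \cite{op} computed divisor multiplication on Hilbert schemes of elliptic surfaces in terms of quasi-Jacobi forms; these include certain parabolic Hitchin systems over curves of genus $0$ and $1$. Nesterov \cite{ne} derived from S-duality conjectural formulas for the genus-one invariants of Higgs moduli. Jiang and Tseng \cite{jt} study divisor multiplication on Hitchin systems through reduced Gromov--Witten theory, with explicit results in rank two and genus two. To our knowledge, modularity of the quantum connection was not known for any $M_{n,d}$ with $n,g\ge2$.

Several of our tools are borrowed. Computing quantum products by deforming to the generic point of a wall is the method of Braverman, Maulik and Okounkov \cite{bmo,mo}. The shape of the connection in Theorem~\ref{kzb} is that of Calaque, Enriquez and Etingof \cite{cee}, extended to root systems in \cite{ty}. The lattice action and its relation to Cherednik algebras come from global Springer theory \cite{yun,oy}. Generic residues, and a non-equivariant $\mathfrak{sl}_2$-triple splitting the perverse filtration, appear in the proof of $P=W$ in \cite{hmms}. The master space of \S\ref{reduction} follows Iritani's approach to quantum GIT \cite{ir}; see also \cite{gyy}.

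\subsection*{Limitations.}
We treat the group $GL_n$, genus-zero invariants, and multiplication by divisors. We prove nothing about products of two classes of higher degree, or about the endoscopic cohomology of the $SL_n$ moduli space. The level-one forms $C_k$ in Theorem~\ref{kzb} are not given in closed form.

\section{Background and Statements}

\subsection{Roots and walls.}
Fix a smooth projective complex curve $\Sigma$ of genus $g$, a rank $n$, and points $p_1,\dots,p_s\in\Sigma$, with $s\ge2$ even and $2g+s\ge4$. These conditions cost nothing, as we shall allow trivial flags. Put
\[
\frh=\Big\{\lambda=(\lambda_{ai})\in\bC^{sn}:\ \sum\lambda_{ai}=0\Big\},\qquad
\Lambda=\frh\cap\bZ^{sn},\qquad \fra=\frh\oplus\bC .
\]
For $\xi=(\lambda,\epsilon)\in\fra$, write $\delta(\xi)=\epsilon$, and let $o=(0,1)$. There are two kinds of \emph{roots} $\alpha\in\frh^*$. The \emph{flag roots} are $\lambda_{ai}-\lambda_{aj}$, $i\ne j$. The \emph{splitting roots of rank $r$}, $0<r<n$, are the sums $\lambda_I$ over sets $I$ having $r$ indices at each $p_a$. The \emph{affine roots} are $\alpha+k\delta$, $k\in\bZ$, and their kernels are the \emph{walls}. Since $s\ge2$, a wall determines its affine root up to sign. A \emph{stability parameter} is a real $\theta\in\fra$ with $\delta(\theta)=1$; it is \emph{generic} if it lies on no wall.

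\subsection{Moduli spaces.}
For generic $\theta$, choose integers $k_{ai}$ so that, for each $a$, the numbers $\theta_{ai}+k_{ai}$ lie in an interval of length less than $1$. Let $\cM^\theta\to\fra$ be the moduli space of stable objects of the following kind:
\begin{itemize}\itemsep0ex
\item a bundle $E$ of rank $n$ and degree $-\sum k_{ai}$;
\item a full flag in each $E_{p_a}$, with graded pieces $L_{ai}$ of parabolic weights $\theta_{ai}+k_{ai}$;
\item an $\epsilon$-connection $E\to E\otimes\omega_\Sigma(\sum p_a)$, whose residues preserve the flags and act on $L_{ai}$ by $\lambda_{ai}+k_{ai}\epsilon$.
\end{itemize}
The fiber $M^\theta$ over $0$ is the parabolic Hitchin system. Scaling the $\epsilon$-connection defines an action of $\bC^\times$, of weight one on $\fra$. For $\xi=(\lambda,\epsilon)$, the universal bundle gives an equivariant divisor class
\[
D_\xi=-\epsilon\int_\Sigma \mathrm{ch}_2(E)-\sum(\lambda_{ai}+k_{ai}\epsilon)\,c_1(L_{ai}).
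\]
Elementary modifications at the $p_a$ show that $\cM^\theta$ and $D_\xi$ do not depend on the $k_{ai}$.

If $\theta$ lies on flag walls, but on no splitting wall, we merge the lines of equal parabolic weight into blocks, on which the residue acts by scalars. The family $\cM^\theta$ then lives over the intersection $\fra^\theta$ of the walls through $\theta$. This produces the Hitchin systems with partial flags. It also produces $M_{n,d}$, with its theta class $\Theta=d\,c_1(E_p)-n\int_\Sigma\mathrm{ch}_2(E)$.

\subsection{Quantum multiplication.}
Let $H(M)$ denote $\bC^\times$-equivariant cohomology with complex coefficients, with the equivariant parameter $\hbar$ set to $1$; the grading restores $\hbar$. The \emph{class} of a curve is the functional $\beta(\xi)=\int D_\xi$ on $\fra^\theta$. The evaluation maps of $\Mbar(M,\beta)$ are proper, so we obtain operators on $H(M)$,
\[
Z_\beta=(-1)^{\cK\cdot\beta}\,\ev_*[\Mbar(M,\beta)]^{\mathrm{vir}},\qquad
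D_\xi\star{}=D_\xi+\sum_{\beta\neq0}\beta(\xi)\,e^{\beta(\zeta)}Z_\beta .
\]
Here $\zeta\in\fra^\theta$ is the K\"ahler parameter, and $\cK=\sum(n-\operatorname{rk}L)\,c_1(L)$, summed over the graded pieces of all flags. The sign only moves the origin of $\zeta$. It is trivial for full flags, since $s$ is even, and for $M_{n,d}$. On $M_{n,d}$, we weight a curve by $q^{\Theta\cdot\beta}$.

\subsection{Kronecker's function.}
With $q=e^{2\pi i\tau}$, let
\begin{equation}\label{fourier}
F(u,v)=\tfrac12\coth\tfrac u2+\tfrac12\coth\tfrac v2-\sum_{j,k\ge1}q^{jk}\big(e^{ju+kv}-e^{-ju-kv}\big).
\end{equation}
By \cite[\S3]{za}, $F$ is meromorphic in $(u,v)$, satisfies $F(u+2\pi i\tau,v)=e^{-v}F(u,v)$, and has the expansion
\begin{equation}\label{taylor}
F(u,v)=\frac{u+v}{uv}\exp\Big(\sum_{k\ge2\text{ even}}\frac{2}{k!}\big(u^k+v^k-(u+v)^k\big)G_k(\tau)\Big),
\end{equation}
where $G_k=-B_k/2k+\sum\sigma_{k-1}(l)q^l$. We put $\kappa=F-1/v$; subscripts $u,v$ denote derivatives. For $\gamma\in SL_2(\bZ)$, write
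\[
J=\gamma_{21}\tau+\gamma_{22},\qquad \varrho=\gamma_{21}/(2\pi iJ),\qquad\text{so that}\quad G_2(\gamma\tau)=J^2\big(G_2(\tau)-\varrho/2\big).
\]

\subsection{New results.}
We begin with the unramified case.

\begin{maintheorem}\label{main}
Let $g\ge2$. There are a finite-dimensional representation $H_n$ of $\mathfrak{sl}_2=\langle\se,\sh,\sff\rangle$ and, for each $d$ prime to $n$, an isomorphism $H(M_{n,d})\cong H_n$, with the following properties.
\begin{enumerate}
\item The operator $\Theta\star$ is a finite sum \eqref{oper}, where $c_d\in\bC$ and $\Omega_{k,d}$ is a holomorphic modular form of weight $k$ for $\Gamma_1(n)$, with values in
\[
\{R\in\End H_n:\ [\sh,R]=(2-k)R,\ [\sff,R]=0\}.
\]
\item For $\gamma\in\Gamma_0(n)$ and $d'\equiv\gamma_{11}d \pmod n$, we have $\Omega_{k,d}(\gamma\tau)=J^k\,\Omega_{k,d'}(\tau)$.
\item Let $\nabla_d=z\,\mathrm d+(\Theta\star{}-c_d)\,\mathrm dq/q$. For every $z$, the gauge transformation $e^{-z\varrho\sff}J^{\sh}$ carries $\gamma^*\nabla_d$ to $\nabla_{d'}$.
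\end{enumerate}
\end{maintheorem}

Next, let $\theta$ be generic and close to $o$. Call a root $\alpha$ positive if $\alpha(\theta)>0$, and write $\zeta=(w,2\pi i\tau)$.

\begin{maintheorem}\label{kzb}
The space $H(M^\theta)$ carries an $\mathfrak{sl}_2$-triple, operators $t_\alpha=t_{-\alpha}$ commuting with it, and $\mathfrak{sl}_2$-doublets $x_\nu$, $y_\nu=[\se,x_\nu]$, linear in $\nu\in\frh$, with the following properties.
\begin{enumerate}
\item Up to scalar-valued functions, $D_\nu\star$ and $D_o\star$ are equal to
\begin{align*}
A_\nu&=y_\nu+\sum_{\alpha>0}\alpha(\nu)\,\kappa\big(\alpha(w),\partial\big)t_\alpha,\\
A_o&=\se+\sum_{k\ge4}C_k(\tau)+\sum_{\alpha>0}\kappa_v\big(\alpha(w),\partial\big)t_\alpha .
\end{align*}
In the term indexed by $\alpha$, the symbol $\partial$ is the nilpotent operator $\ad x_\mu$, for any $\mu$ with $\alpha(\mu)=1$.
\item Each $C_k$ is a modular form of weight $k$ for $SL_2(\bZ)$, with $[\sh,C_k]=(2-k)C_k$ and $[\sff,C_k]=0$.
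\item The connection $\nabla=z\,\mathrm d+A_{\mathrm d\zeta}$ is equivariant under $\Lambda^2\rtimes SL_2(\bZ)$. Its pull-back by $w\mapsto w+2\pi i(\mu\tau+\mu')$ is carried to $\nabla$ by $e^{x_\mu}$. Its pull-back by $(w,\tau)\mapsto(w/J,\gamma\tau)$ is carried to $\nabla$ by $e^{-z\varrho\sff}e^{-\varrho x_w}J^{\sh}$.
\end{enumerate}
\end{maintheorem}

The scalars in (i) are recovered from $D_\xi\star1=D_\xi$. The other chambers give the same connection (\S\ref{elliptic}). Partial flags give restrictions of it, by the next theorem.

Let $X=M^\theta$, with full or partial flags. Let $\theta_0$ be a general point in a codimension-one face of the cell of $\theta$, cut out by an affine root $\ell$ with $\ell(\theta)>0$. Put $\frb=\fra^\theta\cap\ell^\perp$. We consider two cases.
\begin{enumerate}[label=(\Alph*)]
\item $\theta$ is generic and $\ell$ defines a splitting wall, of rank $r$. Then $Y=M'\times M''$ parametrizes the pairs of $\theta_0$-stable summands, and $m=r(n-r)(2g-2+s)$.
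\item $\theta_0$ lies on no splitting wall, and merges a line with an adjacent block of rank $m-1$. Then $Y=M^{\theta_0}$.
\end{enumerate}
In both cases, $X$ contains a $\bP^{m-1}$-bundle over $Y$. Pull-back and push-forward along it define an injection $W:H(Y)\to H(X)$.

\begin{maintheorem}\label{wall}
For each non-zero $b\in\frb^*$, there is a locally constant function $c_b$ on $Y$ with
\[
\sum_{\beta|_\frb=b}Z^X_\beta\,W=W\,(Z^Y_b+c_b).
\]
Thus, for $\xi,\zeta\in\frb$, the map $W$ intertwines the operators $D_\xi\star$ on $Y$ and on $X$, up to a scalar on each component of $Y$.
\end{maintheorem}

\begin{remark}[A check]
Modularity ties the classical cup product to the curve counts. Take $g=0$, $n=2$, $s=4$. Then $M$ is an elliptic surface with a fiber of type $I_0^*$, and the fiber class is $2\hbar$. On the span of $1$ and $D_o$, the two eigenvalues of $D_o$ differ by $1$; let $c$ be their mean. The curves of degree one come from the $24$ roots and from the $6$ nodal fibers of a general deformation. At $w=0$, this gives
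\[
(D_o-c)\star(D_o-c)=\tfrac14+2(24+6)\,q+\dots=\tfrac14(1+240q+\dots).
\]
Theorem~\ref{kzb} requires a multiple of $G_4$, and this is how $60\,G_4$ begins.
\end{remark}

\subsection{Contents of the paper.}
In \S\ref{cycles}, we compute $Z_\beta$ for all $\beta$ not proportional to $\delta$. Theorem~\ref{wall} is proved in \S\ref{reduction}. In \S\ref{connection}, we sum the known terms to Kronecker's function and construct the $\mathfrak{sl}_2$-triple. We do not count the curves in the remaining classes $k\delta$. Instead, \S\ref{generation} shows that their contribution is fixed by commutativity and by the answer in lower rank. Theorems~\ref{kzb} and~\ref{main} follow by induction in \S\ref{proofs}.

\section{Lagrangian cycles and walls}\label{cycles}

\subsection{Standard facts.}\label{facts}
We use the following properties of $\cM=\cM^\theta$. For the construction, smoothness and symplectic form, see \cite{yo,is,al}; for limits and the compactification, \cite{si1,si2}; for wall-crossing, \cite{th}.
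\begin{enumerate}[label=(\alph*)]
\item $\cM$ is quasi-projective and smooth over $\fra^\theta$, with a symplectic form along the fibers. The class $D_\theta$ is ample.
\item Every point has a limit under $t\to0$ in $\bC^\times$. The points with a limit under $t\to\infty$ form the zero fiber $M_{\mathrm{nil}}$ of the proper Hitchin map of $M$. The quotient of $(\cM\times\bC)\setminus(M_{\mathrm{nil}}\times0)$ by $\bC^\times$ compactifies $\cM$.
\item Let $\theta$ be generic. Over a general point of $\frh$, the fiber of $\cM$ is the relative compactified Jacobian of a family of integral spectral curves over an affine space. By (a) and (b), $M$ is therefore non-empty and connected.
\item In cases (A) and (B), let $\cX\to\fra^\theta$ and $\cY\to\frb$ be the families with central fibers $X$ and $Y$. There is a projective birational map $c:\cX\to\overline\cX$, with $D_{\theta_0}$ ample on $\overline\cX$. Its exceptional locus is a bundle $\cP=\bP(V)$ over $\cY\subset\overline\cX$, with normal bundle $V^*(-1)$, whose lines have class $\ell$. Transversally to $\cY$, it is the resolution of the cone of $m\times m$ matrices of rank at most one.
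\end{enumerate}
In case (A), $\overline\cX$ parametrizes $\theta_0$-semistable objects, and $V$ is $\mathrm{Ext}^1$ between the two summands. The local model is the quotient by $\bC^\times$ of the Kuranishi space of their sum, a smooth hypersurface $\ell(\xi)=\langle v,v^*\rangle+\cdots$. In case (B), $c$ forgets a step of the flag, and the matrix is the residue on the merged block, minus a scalar.

On rational curves in $\cP$, we have
\begin{equation}\label{parity}
\cK_X\equiv\cK_Y+c_1(V(1))\pmod2 .
\end{equation}
In case (B), this is immediate from the definition of $\cK$. In case (A), all three terms are even, because $V$ is numerically $2g-2+s$ times a bundle of rank $r(n-r)$.

The normal bundle of $\bP(V)$ in $X$ is its relative cotangent bundle. So the transpose of $W$ satisfies $W^tW=(-1)^{m-1}m$, and $W$ is injective.

\begin{lemma}\label{curves}
Let $\beta\ne0$.
\begin{enumerate}
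\item The evaluation maps $\Mbar(\cM,\beta)\to\cM$ are proper.
\item A stable map of class $\beta$ lies over a point $\xi$ with $\beta(\xi)=0$.
\item In each fiber, the pairs of points joined by such a map form a set which is isotropic for the difference of the two symplectic forms.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a family of maps over a punctured disk, one of whose markings has a limit in $\cM$. Let $\cM_\infty$ be the boundary of the compactification in (b). The limit curve is connected, and has degree zero on $\cM_\infty$. As $\xi$ stays bounded, any component inside $\cM_\infty$ lies in $(M\setminus M_{\mathrm{nil}})/\bC^\times$. There, the Hitchin map shows $\cM_\infty$ to be nef. So every component has non-negative degree, and hence degree zero. A component meeting $\cM$ then misses $\cM_\infty$. By connectedness, the whole limit lies in $\cM$.

(ii) A rational curve gives a bundle $E$ on $\Sigma\times\bP^1$, with an $\epsilon$-connection $\nabla$ along $\Sigma$. Choose a smooth $(1,0)$-connection $\nabla^0$ preserving the flags, and let $R=[\bar\partial,\nabla^0]$ and $\phi=\nabla-\epsilon\nabla^0_\Sigma$. Away from the poles, $\mathrm d\tr(\phi\wedge R)=-\frac\epsilon2\tr R^2$. Stokes' theorem gives $\int_{\bP^1}D_\xi=0$.

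(iii) A holomorphic $2$-form on a $\bP^1$-bundle is pulled back from the base, so it has the same restriction to all sections. Apply this to each component of a topologically constant family of maps.
\end{proof}

\subsection{Lagrangian cycles.}\label{lagr}
Take two of our families, with fibers of dimensions $2a$ and $2a'$, and a linear subspace $\frc$ of their bases. A $\bC^\times$-invariant cycle on their fiber product over $\frc$ is \emph{Lagrangian over $\frc$} if it has dimension $\dim\frc+a+a'$, is proper over both factors, and has isotropic fibers. Each component then dominates $\frc$. Hence \emph{two such cycles which agree over a dense open subset of $\frc$ are equal}. Lagrangian cycles are closed under convolution and under restriction to subspaces of $\frc$, and these operations commute \cite[\S2.7]{cg}. Restricting to the origin gives operators on equivariant cohomology.

The canonical bundle of $\cM$ is trivial. By Lemma~\ref{curves},
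\[
\cZ_\beta=(-1)^{\cK\cdot\beta}\,\ev_*[\Mbar(\cM,\beta)]^{\mathrm{vir}}
\]
is therefore Lagrangian over $\beta^\perp$. Its operator is $Z_\beta$, because the normal line to $\beta^\perp$ has Euler class $\hbar=1$.

\subsection{Crossing a wall.}
Let now $\theta$ be generic, so that $m$ is even at each of its walls. The family $\cM^{\theta'}$ on the other side of the wall $\ell^\perp$ is the flop of $\cM^\theta$ along $\cP$. The common blow-up $\Phi$ is Lagrangian over $\fra$. By \S\ref{lagr}, any composite of flops is the closure of the graph of the evident birational map. This identifies all the spaces $H(M^\theta)$ with a single space $H$.

The group $\Lambda\rtimes S_n^s$ acts on $\fra$, with $\mu\in\Lambda$ acting by $\xi\mapsto\xi+\delta(\xi)\mu$. Relabeling gives isomorphisms $\cM^\theta\cong\cM^{\sigma\theta}$ covering each element $\sigma$, and matching $D_\xi$ with $D_{\sigma\xi}$. So the group acts on $H$. Define
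\[
t_\ell=-WW^t\quad\text{at a splitting wall},\qquad t_\ell=-WW^t-1\quad\text{at a flag wall}.
\]

\begin{proposition}\label{realroots}
\leavevmode
\begin{enumerate}
\item The operator $t_\ell$ on $H$ depends only on the wall, and $Z_{k\delta}$ is independent of $\theta$.
\item For an affine root $\ell$ with $\ell(\theta)>0$, and $j\ge1$, we have $Z_{j\ell}=\frac1jWW^t$. All other $Z_\beta$ vanish, apart from the $Z_{k\delta}$.
\item Crossing from $\ell(\theta)>0$ to $\ell(\theta')<0$ changes $D_\xi$ into $D_\xi+\ell(\xi)t_\ell$.
\item The reflection in a flag wall acts on $H$ as $-t_\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\beta$ is not proportional to $\ell$, the flop is an isomorphism over the general point of $\beta^\perp$. By \S\ref{lagr}, it then preserves $Z_\beta$. Suppose that $\beta$ is proportional neither to $\delta$ nor to an affine root. Then $Z_\beta$ is the same in all chambers, and it vanishes where $\beta(\theta)<0$.

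For multiples of $\ell$, we may likewise pass to any chamber adjacent to $\ell^\perp$, on the same side. The curves then lie in the fibers of $\cP$, so $\cZ_{j\ell}$ is a multiple of $\cP\times_\cY\cP$. The multiple is the two-point invariant of $\mathcal O(-1)^m\to\bP^{m-1}$, which is $(-1)^{m(j-1)}/j$ by \cite[Theorem~3.1]{llw}. The excess intersection formula gives $\Phi W=-W'$, where $W'$ is the correspondence on the other side. Since $\Phi^{-1}=\Phi^t$, this proves (i) and (ii).

On the common blow-up, the strict transform of $D_\xi$ exceeds $D_\xi$ by $\ell(\xi)$ times the exceptional divisor. That divisor acts as $W'W^t=-\Phi WW^t$. This proves (iii) at a splitting wall, where the universal bundles agree outside $\cP$. At a flag wall, the sub-line $L_{ai}$ of the merged block maps to the quotient line $L'_{ai}$ on the other side, with a simple zero along $\ell=0$. So $c_1(L_{ai})$ gains $\hbar$ and $c_1(L_{aj})$ loses $\hbar$, which accounts for the extra $-1$ in $t_\ell$.

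Finally, the fiber of $\Phi$ over a flag wall is the sum of the graph of the relabeling and the exceptional divisor. So the reflection acts as $1+WW^t$.
\end{proof}

\section{Reduction to a wall}\label{reduction}

We prove Theorem~\ref{wall} as an identity of Lagrangian cycles over $\frc=\frb\cap b^\perp$, so the scaling action may be ignored. Put $e=\dim\cY$; then $\dim\cX=e+2m-1$.

\subsection{The master space.}
Choose a tautological line bundle $N$ on $\cX$ of degree one on the lines of $\cP$. In case (A), a ratio of two of the $L_{ai}$ will do; in case (B), the line being merged, or its dual. Twist $N$ by a negative line bundle from $\overline\cX$, so that $c_*N^{-1}$ is globally generated. Normalize $V$ so that $N|_\cP=\mathcal O(1)$.

Let $\cV$ be the GIT quotient by $\bC^\times$ of $\bC\times\mathrm{Spec}_{\overline\cX}\bigoplus_{k\in\bZ}c_*N^k$ which contains the total space of $N$. Transversally to $\cY$, it is
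\[
\cV_0=\big\{(x,v,v^*)\in\bC\oplus V\oplus V^*:\ (x,v)\ne0\big\}/\bC^\times,
\]
with weights $(1,1,-1)$; this is the total space of $\mathcal O(-1)^m\to\bP^m$. So $\cV$ is smooth and quasi-projective. It contains the anticanonical divisor $\cX=\{x=0\}$ and the $\bP^m$-bundle $\overline\cP=\{v^*=0\}$ over $\cY$.

Let a new torus, with equivariant parameter $u$, scale $x$. Its fixed locus is $\cX\sqcup\cY$. The normal bundle $N$ of $\cX$ has weight $u$, and the normal bundle $V\oplus V^*$ of $\cY$ has weights $(-u,u)$. The only complete invariant curves outside the fixed locus are the lines in $\overline\cP$ joining $\cY$ to $\cP$.

The sections of $N^{-1}$ are functions on $\cV$, with common zero locus $\cX\cup\overline\cP$. A connected complete curve that meets $\overline\cP$ therefore lies in $\cX\cup\overline\cP$. Moreover, $N^{-1}$ is globally generated away from $\cP$. Restricting to the general point of $\beta^\perp$, we find
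\begin{equation}\label{negative}
N\cdot\beta\le0\quad\text{whenever } \beta|_\frb=b \text{ and } \cZ^X_\beta\ne0 .
\end{equation}
Together with $\beta(\theta)>0$, this shows that the sum in the theorem is finite.

\subsection{One cycle.}
Consider the two-pointed stable maps to $\cV$ of degree $0$ on $\cX$ and of degree $b(\xi)$ on $D_\xi$, $\xi\in\frb$. The class $\overline\cK=\cK_X-(\cK_X\cdot\ell)N$ descends to $\overline\cX$; we weight the virtual class by $(-1)^{\overline\cK\cdot\beta}$. Require the first marking to lie on $\overline\cP$, and project it to $\cY$. The resulting map to $\cY\times\cV$ is proper, by Lemma~\ref{curves}(i) for $\cX$ and $\cY$. Pushing forward gives an equivariant class $\cZ$ of dimension $e+m-1$.

Apply parts (ii) and (iii) of the same lemma to each component of a curve, after projecting $\overline\cP$ to $\cY$. They show that $\cZ$ is supported on
\[
(\cR\times_\cY\overline\cP)\cup\cR',\qquad \cR\subset\cY\times\cY,\quad\cR'\subset\cY\times\cX,
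\]
where $\cR$ and $\cR'$ lie over $\frc$ and have isotropic fibers. Thus $\dim\cR\le e-1$ and $\dim\cR'\le e+m-2$. It follows that $\cZ=\cZ'\times_\cY\overline\cP$, for a cycle $\cZ'$ which is Lagrangian over $\frc$. Restricting the second marking to the two fixed loci gives
\begin{equation}\label{restrictions}
\cZ|_\cY=u^m\cZ'+(\text{cycles of smaller dimension}),\qquad \cZ|_\cX=W\cZ'.
\end{equation}
We compute both by virtual localization \cite{gp}, keeping only the cycles of dimensions $e-1$ and $e+m-2$, respectively.

Fixed loci are indexed by trees. Their vertices are maps to $\cX$ or to $\cY$, possibly from a single point, and their edges are covers of the invariant lines. The virtual class is the product of the vertex classes, cut by the incidence conditions.

\begin{lemma}\label{trees}
A tree which contributes has exactly one non-constant vertex. It is either a single $\cX$-vertex, or a star whose center is a $\cY$-vertex carrying the first marking.
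\end{lemma}

\begin{proof}
Intersection with a principal divisor kills every class supported on that divisor. We use this three times.

At an $\cX$-vertex, each edge imposes incidence with $\cP\subset\cX$, and so does the first marking. This intersection factors through the principal divisor $\ell=0$. The function $\ell$ is constant on connected curves, so two incidences at the same vertex give zero. This leaves the two shapes listed.

A non-constant vertex whose class vanishes on $\frb$ is an $\cX$-vertex, of class proportional to $\ell$. It already lies over $\ell=0$, so a single incidence gives zero. A vertex whose class on $\frb$ is not proportional to $b$ forces the curve to lie over a proper subspace of $\frc$, where the support is too small.

Every non-constant vertex thus forces $b(\xi)=0$. If there are two, separate them by cutting the curve at a node over $\cY$. Regluing is an intersection with the diagonal of $\cY$. This factors through the principal divisor $b(\xi_1)=b(\xi_2)$, which contains the support.
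\end{proof}

\begin{proof}[Proof of Theorem~\ref{wall}]
If the center of a star is non-constant, the star has no edges, since the degree on $\cX$ is zero.

Put the second marking on $\cY$. A non-constant center, on which $V$ has degree $k$, contributes its virtual class times
\[
\frac{u^m\cdot(-u)^mu^m}{(-u)^{m+k}u^{m-k}}=(-1)^ku^m .
\]
By \eqref{parity}, these terms add up to $u^m\cZ^Y_b$. A constant center carries both markings, so it contributes a cycle on the diagonal. Hence $\cZ'=\cZ^Y_b+c'$, with $c'$ locally constant.

Now put the second marking on an $\cX$-vertex. If that vertex is constant, so is the center, and we obtain a locally constant multiple of $W$. Otherwise, the vertex has a class $\beta$ with $\beta|_\frb=b$. The rest of the curve maps to one fiber of $\overline\cP\to\cY$, with degree $k=-N\cdot\beta$. The space $\Mbar(\cX,\beta)\times_\cX\cP$ already has virtual dimension $e+m-2$, so we may discard all its cohomology classes of positive degree. The contribution is therefore
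\[
a_k\,(-1)^{(\overline\cK-\cK_X)\cdot\beta}\cZ^X_\beta W=a_k\,(-1)^{mk}\cZ_\beta^XW,
\]
where $a_k$ depends only on $k$ and $m$, and $a_0=1$. By \eqref{negative}, all relevant $\beta$ occur. In view of \eqref{restrictions}, it remains to show that $a_k=(-1)^{mk}$.

The Euler class of $R\Gamma(N)$ on the vertex and the restriction of the second marking together give $u/u^{1-k}=u^k$. The node gives $u/\omega$, where $\omega$ is the tangent weight of the adjoining edge. Compare this with the class
\[
S_k(z)=\ev_{2*}\Big(\frac{\ev_1^*[\bP^m]}{z-\psi_2}\cap[\Mbar(\cV_0,k)]^{\mathrm{vir}}\Big)
\]
on $\bP^m$, restricted to a point of the fixed hyperplane. By the proof of Lemma~\ref{trees}, the latter is a sum over the same stars, with the non-constant vertex replaced by the second marking. The factors $u^k$ and $u/\omega$ are replaced by $u/(z+\omega)$. So $a_k=u^kS_k(0)$.

Let $h$ be the hyperplane class, and give the fibers of $\cV_0\to\bP^m$ an auxiliary weight $\eta$. Givental's mirror theorem for concave bundles \cite{gi} gives the degree $k$ term of the small $J$-function of $\cV_0$ as
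\[
\frac{\prod_{j=0}^{k-1}(\eta-h-jz)^m}{\prod_{j=1}^k(h+jz)^m(h+u+jz)},
\]
with trivial mirror map. Multiplying this term by $(\eta-h-kz)^m$ amounts to applying a differential operator, and yields a series of the form $(\eta-h)^m+O(1/z)$. That series is therefore the two-point series with insertion $(\eta-h)^m=[\bP^m]$. Divide by this class to undo the push-forward from $\bP^m$, and set $\eta=0$. The result is
\[
S_k(z)=\frac{(-1)^{mk}}{\prod_{j=1}^k(h+u+jz)}.
\]
At $h=z=0$, we get $a_k=(-1)^{mk}$. The last assertion of the theorem follows, since $D_\xi W=WD_\xi$ for $\xi\in\frb$.
\end{proof}

\section{The elliptic connection}\label{connection}

\subsection{The perverse filtration.}
Let $\theta$ be generic, and let $\pi$ be the Hitchin map of $M$. The decomposition theorem \cite{bbd} applies equivariantly to $R\pi_*\bC[\dim M]$, and perverse truncation gives an increasing filtration $P$ on $H$. Say that an operator has \emph{order at most $k$} if it maps each $P_j$ to $P_{j+k}$. Divisors have order at most $2$. Ample divisors satisfy hard Lefschetz: their $j$th power maps $\mathrm{Gr}_{-j}$ isomorphically to $\mathrm{Gr}_j$.

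A cycle of middle dimension, supported on a fiber product over the Hitchin base, is a morphism of the shifted direct images \cite[\S8.6]{cg}. So it has order at most $0$. This applies to $Z_\beta$, to $t_\ell$ and to the flops. It also applies to $W$ in case (A), with the tensor product filtration on $H(M')\otimes H(M'')$, because multiplication of characteristic polynomials is a finite map.

\begin{lemma}
The lattice $\Lambda$ acts trivially on $\mathrm{Gr}^PH$.
\end{lemma}

\begin{proof}
Restrict $\cM$ to a general line in $\frh$. Away from the origin, $\mu\in\Lambda$ acts on the compactified Jacobians of (\ref{facts}.c) by tensoring with a line bundle of degree zero. This is a section of a smooth group scheme with connected fibers. By the homotopy lemma \cite[Lemme~3.2.3]{ln}, it acts trivially on the perverse cohomology sheaves of the direct image. The family is smooth and its Hitchin map is proper, so the direct image for $M$ is obtained by taking nearby cycles. That functor is exact for the perverse $t$-structure.
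\end{proof}

Write the action of $\mu$ as $e^{-x_\mu}$, and extend $x_\mu$ linearly to $\frh$. The $x_\mu$ commute, and have order at most $-1$. By symmetry, $e^{\ad x_\mu}t_{\alpha+k\delta}=t_{\alpha+(k+\alpha(\mu))\delta}$. So $t_{\alpha+k\delta}$ is a polynomial in $k$. With $\partial$ as in Theorem~\ref{kzb},
\[
t_{\alpha+k\delta}=e^{k\partial}t_\alpha,\qquad [x_\mu,\partial^jt_\alpha]=\alpha(\mu)\,\partial^{j+1}t_\alpha .
\]

\subsection{Summing over the roots.}\label{elliptic}
By Proposition~\ref{realroots}, $D_\xi\star$ differs by a scalar from
\[
A_\xi(\zeta)=D_\xi-\sum_{\ell(\theta)>0}\ell(\xi)\frac{e^{\ell(\zeta)}}{1-e^{\ell(\zeta)}}\,t_\ell+\delta(\xi)\sum_{k\ge1}kq^kZ_{k\delta}.
\]
The first sum is meromorphic for $|q|<1$; the second is formal for now. By part (iii) of the proposition, $A_\xi$ does not depend on the chamber. Take $\theta$ close to $o$, and put $\chi(v)=1/(e^v-1)-1/v$. Comparison with \eqref{fourier} gives
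\begin{equation}\label{Aform}
A_\nu=y_\nu+\sum_{\alpha>0}\alpha(\nu)\kappa(\alpha(w),\partial)t_\alpha,\qquad
A_o=C+\sum_{\alpha>0}\kappa_v(\alpha(w),\partial)t_\alpha,
\end{equation}
where we define
\begin{equation}\label{yC}
y_\nu=D_\nu-\sum_{\alpha>0}\alpha(\nu)\chi(\partial)t_\alpha,\qquad
C=D_o-\sum_{\alpha>0}\chi'(\partial)t_\alpha+\sum_{k\ge1}kq^kZ_{k\delta}.
\end{equation}

Independence of the chamber gives $e^{-\ad x_\mu}A_\xi(\zeta)=A_{\mu\xi}(\mu\zeta)$ for $\mu\in\Lambda$. This is the lattice part of Theorem~\ref{kzb}(iii). Insert \eqref{Aform} and use the quasi-periodicity of $F$. Writing $a=\alpha(\mu)$, we obtain
\begin{equation}\label{translate}
\begin{split}
e^{-\ad x_\mu}y_\nu&=y_\nu+\sum_{\alpha>0}\alpha(\nu)\frac{e^{-a\partial}-1}{\partial}\,t_\alpha,\\
e^{-\ad x_\mu}C&=C+y_\mu+\sum_{\alpha>0}\frac{1-a\partial-e^{-a\partial}}{\partial^2}\,t_\alpha .
\end{split}
\end{equation}
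Both sides are polynomial in $\mu$, so these identities hold for all $\mu\in\frh$. Their linear terms are
\begin{equation}\label{brackets}
[x_\mu,y_\nu]=\sum_{\alpha>0}\alpha(\mu)\alpha(\nu)\,t_\alpha,\qquad [C,x_\mu]=y_\mu .
\end{equation}

\subsection{Commutativity.}\label{commute}
Let $\cQ=\bC[G_2,G_4,G_6]$ be the graded ring of quasi-modular forms, and $\cQ_+$ its ideal of positive weight. By \eqref{taylor}, $\kappa=1/u+\kappa^+$, where $\kappa^+$ is a power series whose coefficient of $u^iv^j$ lies in $\cQ_{i+j+1}$. Put
\[
B=A_o|_{w=0}=C+\sum_{\alpha>0}\kappa^+_v(0,\partial)t_\alpha\ \in\ \End(H)[[q]].
\]
Quantum multiplications commute, so $[A_o,A_\nu]=0$. Expand this identity at $w=0$. The terms of degrees $-1$ and $0$, together with \eqref{brackets}, give
\begin{equation}\label{adB}
\begin{split}
[B,t_\alpha]&=0,\qquad\qquad [B,x_\nu]=y_\nu-\sum_{\alpha>0}\alpha(\nu)\,\partial\,\kappa^+_v(0,\partial)t_\alpha,\\
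[B,y_\nu]&=-\sum_{\alpha>0}\alpha(\nu)\big[B,\kappa^+(0,\partial)t_\alpha\big]
-\sum_{\alpha,\alpha'>0}\frac{\alpha(\nu)\alpha'(w)}{\alpha(w)}\big[\kappa^+_{uv}(0,\partial)t_{\alpha'},t_\alpha\big],
\end{split}
\end{equation}
for any $w$ off the walls. The brackets with $B$ on the right can be expanded using the first line.

Let $\cU\subset\End H$ be the algebra generated by all $x_\nu$, $t_\alpha$, $y_\nu$. Assign them the weights $-1$, $0$, $1$, and give $\cQ_k$ the weight $k$. Then \eqref{adB} says that \emph{$\ad B$ takes a generator of weight $i$ to a $\cQ$-linear combination of words in the generators, of total weight $i+2$}. Modulo $\cQ_+$, it takes $x_\nu$ to $y_\nu$ and kills $y_\nu$ and $t_\alpha$.

Fix, for all ranks at once, a linear functional $\varphi$ on $\bC[[q]]$ with $\varphi(1)=1$ and $\varphi(\cQ_+)=0$. The operator $\Delta=\varphi(B)$ satisfies
\begin{equation}\label{Delta}
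[\Delta,x_\nu]=y_\nu,\qquad[\Delta,y_\nu]=0,\qquad[\Delta,t_\alpha]=0 .
\end{equation}
Applying $\ad\Delta$ twice to $[x_\mu,x_\nu]=0$ gives $[y_\mu,y_\nu]=0$.

The difference $\Delta-D_o$ has order at most $0$. So $y_\nu$ has order at most $1$, and by \eqref{yC} so does $D_\nu$. Consequently, $\Delta$ induces the same map of degree $2$ on $\mathrm{Gr}^PH$ as the ample class $D_\theta$, and it satisfies hard Lefschetz.

\subsection{The Lefschetz triple.}\label{triple}
The following splitting is due to Deligne \cite{de}.

\begin{lemma}\label{deligne}
Let $\Delta$ be an operator of order at most $2$ on a finite-dimensional filtered space, satisfying hard Lefschetz. There is a unique $\mathfrak{sl}_2$-triple such that $\sh$ splits the filtration, $\se$ is the component of $\Delta$ of $\sh$-degree $2$, and $[\sff,\Delta-\se]=0$. It is compatible with sums, tensor products and duals, and is unchanged when a scalar is added to $\Delta$. Filtered maps commuting with $\Delta$ are $\mathfrak{sl}_2$-linear.
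\end{lemma}

\begin{proof}
Start from any splitting; hard Lefschetz completes $\se,\sh$ to a triple. The automorphisms which are the identity on the associated graded space act simply transitively on splittings. Let $R$ have degree $-j<0$. Conjugation by $1+R$ adds $[R,\se]$ to the component of $\Delta$ of degree $2-j$, and does not change the higher components. Now $\ad\se$ is injective in degree $-j$, and its image is a complement to $\ker\ad\sff$ in degree $2-j$. Induction on $j$ gives existence and uniqueness.

The compatibilities follow from uniqueness. For a filtered map $\phi$ commuting with $\Delta$, apply uniqueness to the automorphism $1+\phi$ of the direct sum of its source and target.
\end{proof}

We give $H$ the triple defined by $P$ and $\Delta$. By \eqref{Delta}, $t_\alpha$ and $(x_\nu,y_\nu)$ define filtered maps to $\End H$ from the trivial and the standard representation, intertwining $\se$ with $\ad\Delta$. So $t_\alpha$ commutes with the triple, and $(x_\nu,y_\nu)$ is a doublet. The weights of \S\ref{commute} are thus the $\sh$-degrees of the generators.

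\section{Generation from lower rank}\label{generation}

Assume $n\ge2$. For a splitting root $\alpha$, write $W_\alpha$ for the map $W$ of the wall $\alpha^\perp$, taken near $o$. Its image is that of $t_\alpha$.

\begin{proposition}\label{generates}
The images of the $W_\alpha$ generate $H$ as a $\cU$-module.
\end{proposition}

\begin{proof}
Suppose that the quotient module $\overline H$ is non-zero. The operator $D_o=B|_{q=0}$ acts on it, by \eqref{adB}. On $\overline H$, the $\partial^jt_\alpha$ vanish for splitting roots, while for a flag root $t_\alpha$ is minus the reflection $s_\alpha$.

\emph{A Cherednik algebra.} Let $\frh_a\subset\frh$ consist of the vectors supported at $p_a$. Let $\cU_1\subset\End\overline H$ be generated by the first copy of $S_n$ and by the $x_\nu,y_\nu$ with $\nu\in\frh_1$. These are $S_n$-equivariant in $\nu$, and satisfy
\[
[x_\mu,x_\nu]=[y_\mu,y_\nu]=0,\qquad[x_\mu,y_\nu]=-\sum_{\alpha>0}\alpha(\mu)\alpha(\nu)s_\alpha,
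\]
summed over flag roots. So $\cU_1$ is a quotient of the rational Cherednik algebra of $S_n$ with parameters $t=0$, $c\ne0$. By \cite[Theorem~1.24]{eg}, each of its simple modules $K$ is the regular representation of $S_n$. Fix a composition factor $K$ of $\overline H$.

By \eqref{yC}, we may replace $y_\nu$ by $D_\nu$ among the generators; it follows that $\ad D_o$ preserves $\cU_1$. A derivation of a finite-dimensional complex algebra preserves each maximal ideal, and is inner on the quotient. So $\ad D_o$ is induced by an operator on $K$, which we still call $D_o$.

\emph{Integrality.} Let $\nu_a\in\frh_a$ be the vector $(1,0,\dots,0)-\frac1n(1,\dots,1)$, and put $D=D_{\nu_1}$. We have $D-D_{\nu_2}=c_1(L_{21}\otimes L_{11}^{-1})$. By localization, this operator has integer eigenvalues on $H$. On $\overline H$, the operator $D_{\nu_2}$ commutes with $\cU_1$, by \eqref{yC} and \eqref{brackets}. So $K$ is a subquotient of one of its generalized eigenspaces. Hence the eigenvalues of $D$ on $K$ differ by integers.

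\emph{Two matrix identities.} Number the lines so that the roots $\lambda_{11}-\lambda_{1i}$ are positive, and let $S$ be the sum of their reflections. Put $U=\exp x_{\nu_1}$ and $\partial=\ad x_{\nu_1}$. By \eqref{yC} and \eqref{brackets}, on $\overline H$,
\[
\partial C=-y_{\nu_1},\quad\partial y_{\nu_1}=-S,\quad D=y_{\nu_1}-\chi(\partial)S,\quad D_o\equiv C|_{q=0}-\chi'(\partial)S \pmod{\ker\partial}.
\]
Applying $e^\partial-1$ to the last two gives $UDU^{-1}=D-S$ and $UD_oU^{-1}=D_o-D+S$. Equivalently,
\[
R:=(D+1)U-UD=(1+S)U,\qquad[D_o,U]=UD .
\]
All these operators preserve the $n$-dimensional space $K^{S_{n-1}}$, to which we restrict them. There, $S$ has the eigenvalue $n-1$ once and $-1$ otherwise. So $R$ has rank one.

\emph{Traces.} Define linear functionals on $\bC[a]$ and on $\bC[a,b]$ by
\[
\phi(f)=\tr\big(f(D)U\big),\qquad\psi\big(f(a)g(b)\big)=\tr\big(f(D)\,U\,g(D)\,U\big).
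\]
Since $D_o$ commutes with $D$, and commutators are traceless, $\phi$ kills the multiples of $a$ and $\psi$ kills the multiples of $a+b$. As $U$ is unipotent, $\phi(f)=nf(0)$. In particular, $0$ is an eigenvalue of $D$, so all its eigenvalues are integers. Because $R$ has rank one,
\[
\psi\big((1-(a-b)^2)f(a)\big)=\tr\big(f(D)R^2\big)=\tr\big(f(D)R\big)\tr R=n^2f(0).
\]
Choose $f$ with $f(D)=(1-4D^2)^{-1}$; then $f(0)=1$. Setting $b=-a$, we see that the left side is $\tr U^2=n$. So $n=n^2$, a contradiction.
\end{proof}

\begin{proposition}\label{unique}
If $R\in\End H$ commutes with $\cU$, and acts by a scalar on the image of each $W_\alpha$, then $R$ is a scalar.
\end{proposition}

\begin{proof}
By Proposition~\ref{generates}, it suffices to show that the scalars agree. The algebra $\cU$ contains $S_n^s$, so the scalar depends only on the rank of $\alpha$.

Let $\alpha=\lambda_I$ have rank $r\ge2$. Split $I$ into two parts, to write $\alpha=\alpha'+\alpha''$ with ranks $1$ and $r-1$. The only roots restricting to non-zero multiples of $\alpha'$ on $\alpha^\perp$ are $\pm\alpha'$ and $\pm\alpha''$. So Theorem~\ref{wall} gives
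\[
(t_{\alpha'}+t_{\alpha''})W_\alpha=W_\alpha(t_{\alpha'}\otimes1+c).
\]
The right side is not zero, since $t_{\alpha'}$ is a non-zero operator on $H(M')$ which kills $1$. Hence the image of $W_\alpha$ meets the sum of the images of $W_{\alpha'}$ and $W_{\alpha''}$. The scalar for rank $r$ is then equal to that for rank $1$ or for rank $r-1$, and we conclude by induction on $r$.
\end{proof}

\section{Proofs of Theorems 1 and 2}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{kzb}(i, ii)]
By \eqref{Aform} and \S\ref{triple}, we must show that $C=\se+\sum_{k\ge4}C_k$, up to a scalar series. We use induction on $n$. For $n=1$, $M$ is the cotangent bundle of the Jacobian, and $C$ is its classical Lefschetz operator.

Let $n\ge2$, and let $\alpha$ be a splitting root. Write $\equiv$ for equality up to scalar multiples of $W=W_\alpha$. Theorem~\ref{wall} gives $A_\xi(\zeta)W\equiv WA^Y_\xi(\zeta)$ for $\xi,\zeta\in\alpha^\perp$. By the K\"unneth formula, $A^Y$ is the sum of the operators for $M'$ and $M''$. Take $\xi=o$, or $\xi=w$, and let $w\to0$. With $T$ the sum of the operators $t$ over all positive roots, we get
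\[
BW\equiv WB^Y,\qquad TW\equiv WT^Y .
\]
Applying $\varphi$ and Lemma~\ref{deligne} shows that $W$ is $\mathfrak{sl}_2$-linear. We now apply Proposition~\ref{unique} three times, coefficient by coefficient in $q$. In each case, its hypothesis on the image of $W$ holds by the displayed relations and by induction.

\emph{Quasi-modularity.} Let $B_j$ be the component of $B$ of $\sh$-degree $j$, and let $\psi$ be a functional on $\bC[[q]]$ which kills $\cQ_{2-j}$. By \S\ref{commute}, $\psi(B_j)$ commutes with $\cU$. So it is a scalar, and it vanishes if $j\ne0$. After subtracting a scalar series, $B_j$ thus has entries in $\cQ_{2-j}$, for every $j$. The same then holds for $C$.

\emph{Absence of $G_2$.} The Laurent coefficients of the $A_\xi$ at $w=0$ now lie in $\cQ$, so we may apply the derivation $\cD=\partial/\partial G_2+2\ad x_w$. By \eqref{taylor}, $\partial F/\partial G_2=-2uvF$. Together with \eqref{brackets}, this gives
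\begin{equation}\label{anomaly}
\cD A_\nu=0,\qquad\cD A_o=R-2A_w,\qquad\text{where}\quad R=\frac{\partial C}{\partial G_2}=\frac{\partial B}{\partial G_2}+2T .
\end{equation}
Applying $\cD$ to $[A_o,A_\nu]=0$ yields $[R,A_\nu]=0$. Also $[R,x_\nu]=0$, by \eqref{brackets}. The polar part of $A_\nu$ shows that $R$ commutes with the $t_\alpha$, and it then commutes with $y_\nu$. So $R$ is a scalar. After subtracting a scalar multiple of $G_2$, we have $R=0$, and the entries of $C$ are modular forms. There are none of weight $2$. The term of weight $0$ is the component of $\Delta$ of degree $2$, which is $\se$.

\emph{Lowest weights.} Let now $R=[\sff,C]+\sh=[\sff,B]+\sh$. From \eqref{Aform} and \eqref{brackets},
\[
[\sff,A_\nu]=x_\nu,\qquad[A_o,x_\nu]=y_\nu-\sum_{\alpha>0}\alpha(\nu)\,\partial\,\kappa_v(\alpha(w),\partial)t_\alpha=[\sh,A_\nu].
\]
Applying $\ad\sff$ to $[A_o,A_\nu]=0$ and to $[C,x_\nu]=y_\nu$ gives $[R,A_\nu]=[R,x_\nu]=0$. As before, $R$ is a scalar. It is traceless, so it is zero. Thus $[\sff,C_k]=0$ for all $k$.
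\end{proof}

\begin{proof}[Proof of Theorem~\ref{kzb}(iii)]
Translations were treated in \S\ref{elliptic}. Let $\gamma\in SL_2(\bZ)$, and put $\sigma=2\pi i\tau$. Homogeneity, the transformation law of $G_2$, and \eqref{anomaly} with $R=0$ give
\[
J^{\ad\sh}\gamma^*A_\nu=J\,e^{\varrho\ad x_w}A_\nu,\qquad
J^{\ad\sh}\gamma^*A_o=J^2e^{\varrho\ad x_w}(A_o+\varrho A_w).
\]
We also have
\[
\gamma^*\mathrm dw=(\mathrm dw-\varrho w\,\mathrm d\sigma)/J,\quad\gamma^*\mathrm d\sigma=\mathrm d\sigma/J^2,\quad \mathrm d\log J=\varrho\,\mathrm d\sigma,\quad \mathrm d\varrho=-\varrho^2\mathrm d\sigma.
\]
So conjugation by $e^{-\varrho x_w}J^{\sh}$ takes $\gamma^*\nabla$ to $\nabla+z\varrho\,(x_{\mathrm dw}-\sh\,\mathrm d\sigma)$. Since $[\sff,A_\nu]=x_\nu$ and $[\sff,A_o]=-\sh$, conjugation by $e^{-z\varrho\sff}$ removes the last term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $s=2$. Let $H_n\subset H$ be the subspace on which all reflections of $S_n^s$ act by $-1$. It is preserved by the triple, and does not involve $d$.

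Choose $\mu\in\frh$ with $\mu_{1i}\equiv-d/n\pmod\bZ$ and $\mu_{2i}=0$, and let $\theta_0=(\mu,1)$. Flag roots are integral on $\mu$. A splitting root of rank $r$ has $\alpha(\mu)\equiv-rd/n$, which is not an integer. So $M^{\theta_0}=M_{n,d}$ and $\Theta=nD_{\theta_0}$.

We reach $\theta_0$ from an adjacent chamber by merging one line at a time. The composite $W:H(M_{n,d})\to H$ of the maps of case (B) is given by the bundle of full flags. By Theorem~\ref{wall}, it intertwines $\Theta\star$, up to a scalar, with $nA_{\theta_0}(2\pi in\tau\,\theta_0)$. There is a single scalar, because $M_{n,d}$ is connected and so meets one component of each intermediate space.

Forgetting the flags is a smooth base change of a product of Springer resolutions. By Proposition~\ref{realroots}(iv), the reflections in the walls through $\theta_0$ act as in Springer theory. The sign component of the Springer sheaf is supported at the zero orbit, and is included by the class of the flag variety \cite[Chs.~3, 8]{cg}. So the image of $W$ is the subspace on which these reflections act by $-1$. They are the operators $e^{-\ad x_\mu}s_\alpha$. Hence $e^{x_\mu}W$ is an isomorphism $H(M_{n,d})\cong H_n$.

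For real $a$, define functions $E^a_k$ by
\[
\sum_{k\ge2}E^a_k(\tau)\,v^{k-2}=\frac1{v^2}+\frac{\partial}{\partial v}\Big(e^{av}F(2\pi ia\tau,v)\Big).
\]
They depend only on $a$ modulo $\bZ$. For integral $a$, the right side means its limit $\kappa^+_v(0,v)$, so that $E^0_k$ is a multiple of $G_k$. Combining \eqref{Aform} and \eqref{translate}, we find on $H_n$, up to a scalar,
\begin{equation}\label{final}
\frac1n\,\Theta\star{}=\se+\sum_{k\ge4}C_k(n\tau)+\sum_{k\ge2}\sum_{r=0}^{n-1}E_k^{-rd/n}(n\tau)\,t_{k,r}.
\end{equation}
Here $t_{k,r}=\frac12\sum\partial^{k-2}t_\alpha$, summed over the splitting roots of rank $r$ if $r>0$, and over the flag roots if $r=0$. These operators are independent of $d$, commute with $S_n^s$ and with $\sff$, and have $\sh$-degree $2-k$.

Next, we fix the scalar. Before setting $\hbar=1$, the map $e^{x_\mu}W$ is homogeneous. So the image $v_0$ of the unit spans the part of $H_n$ of lowest cohomological degree, for every $d$. The $t_{2,r}$ preserve that line. Subtract constants from them, so that they kill $v_0$. This removes $t_{2,0}$, which is scalar on $H_n$, and with it the only occurrence of $G_2$. Now $\Theta\star1$ is independent of $q$. Taking its component in the highest $\sh$-degree present in $v_0$ shows that the scalar missing from \eqref{final} is constant. After replacing $(\se,\sff)$ by $(n\se,\sff/n)$, we obtain \eqref{oper}.

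By \eqref{taylor}, $F(u/J,v/J;\gamma\tau)=Je^{\varrho uv}F(u,v;\tau)$. It follows that
\[
E^a_k(\gamma\tau)=J^kE_k^{\gamma_{11}a}(\tau)\qquad\text{if } a\notin\bZ,\quad \gamma_{12}a\in\bZ .
\]
For a general $\gamma$, the argument of $F$ becomes another torsion point, and \eqref{fourier} shows that $E^a_k$ is holomorphic at every cusp. An element of $\Gamma_0(n)$ acts on $n\tau$ by a matrix of $SL_2(\bZ)$ with the same $\gamma_{11}$, the same factor $J$, and upper right entry divisible by $n$. This proves (i) and (ii). Part (iii) is the computation in the proof of Theorem~\ref{kzb}(iii), with the terms in $w$ omitted.
\end{proof}

\end{document}
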